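\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\h}{\mathfrak h}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Vol}{\operatorname{Vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{NNTheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{Convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Cheeger constants of random hyperelliptic surfaces]
{Cheeger constants of random hyperelliptic translation surfaces and the continuum random tree}
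\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Cheeger constant of a Masur--Veech random translation surface of area one in a hyperelliptic component of genus $g$ has order $g^{-3/4}$, and we find its limit law. The same law holds for random flat spheres in the stratum $\cQ(n-4,-1^n)$, where Rafi and Zorich had obtained the upper bound $\sqrt{\log n/n}$.

The result follows from a limit theorem for the short saddle connections which cut the sphere into two parts of comparable area. Their statistics are not Poisson: they are those of Poisson marks on the Brownian continuum random tree.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Cheeger constant of a closed surface $Y$ with a metric is
$$
\h(Y)=\inf_U\frac{|\partial U|}{\min\{\area(U),\,\area(Y\setminus U)\}}\,,
$$
where $U$ runs over domains, not necessarily connected, with piecewise smooth boundary, and $|\cdot|$ denotes length. We determine its asymptotic distribution for Masur--Veech random surfaces in the hyperelliptic components of strata of Abelian differentials of large genus.

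\subsection{The limit law of the Cheeger constant}

Let $X_n$ be a Masur--Veech random flat sphere of area $1/2$ in the stratum $\cQ(n-4,-1^n)$. Its canonical double cover $\hat X_n$ is a Masur--Veech random translation surface of area $1$. It belongs to $\cH^{hyp}(2g-2)$ when $n=2g+1$, and to $\cH^{hyp}(g-1,g-1)$ when $n=2g+2$.

\begin{theorem}\label{th:cheeger}
As $n\to\infty$, the ratio $\h(\hat X_n)/\h(X_n)$ tends to $1$ in probability, and for every $s>0$
\begin{equation}\label{eq:law}
\lim_{n\to\infty}\P\big(n^{3/4}\,\h(X_n)>s\big)=\E\,e^{-s^2W/4},
\qquad\text{where}\quad W=\int_\cT m(u)^2\,\lambda(du)\,.
\end{equation}
\end{theorem}

Here $\cT$ is the Brownian continuum random tree of Aldous~\cite{Aldous}, normalized as the limit of uniform labelled trees on $n$ vertices with edges of length $n^{-1/2}$. It carries a length measure $\lambda$ and a probability measure called mass. The complement of $\lambda$-almost every point $u$ has two components, and $m(u)\in(0,1/2]$ is the smaller of their masses. Almost surely $0<W<\infty$, so~\eqref{eq:law} defines a probability distribution on $(0,\infty)$.

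The best previous estimate is due to K.~Rafi and A.~Zorich~\cite[Theorem~H]{RZ}, who proved that $\E\,\h(X_n)=O(\sqrt{\log n/n})$ for odd $n$. Theorem~\ref{th:cheeger} shows that the typical value is smaller by a power of $n$. It is a statement about convergence in distribution; we do not prove convergence of the expectations.

\subsection{Counting balanced loops}

Let $z$ be the zero of $X_n$. A \emph{loop} is a saddle connection from $z$ to itself. A loop $\gamma$ separates the sphere into two discs. Denote by $x(\gamma)\in(0,1/2]$ the fraction of the area contained in the smaller one.

\begin{theorem}\label{th:loops}
As $n\to\infty$, the point process
$$
\big\{\big(x(\gamma),\,n^{3/4}|\gamma|\big)\ :\ \gamma\text{ is a loop on }X_n\big\}\subset(0,1/2]\times[0,\infty)
$$
converges in distribution, in the vague topology, to $\{(m(u_i),t_i)\}$, where, conditionally on $\cT$, the points $(u_i,t_i)$ form a Poisson process on $\cT\times[0,\infty)$ of intensity $\lambda(du)\cdot2t\,dt$.
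\end{theorem}

For comparison, the shortest loops have length of order $1/n$, cut off a bounded number of poles, and have Poisson statistics~\cite[Theorems~K and~L]{RZ}. In Theorem~\ref{th:loops} the intensity itself remains random in the limit.

\subsection*{Strategy of the proof}
The volume formula of Athreya, Eskin and Zorich~\cite{AEZ} implies that a suitably weighted volume $Z_n$ of the stratum satisfies
\begin{equation}\label{eq:cayley}
Z_n\sim\frac1\pi\left(\frac{2\pi}{e}\right)^{n}n^{n-2}\,.
\end{equation}
Up to an exponential factor, this is Cayley's number of labelled trees. We express the factorial moments of the number of balanced loops through products of volumes of smaller strata. By~\eqref{eq:cayley} the result agrees, term by term, with a count of labelled trees with marked edges.

The usual surgery collapsing a saddle connection requires it to be much shorter than the others. It is not available here, since about $\sqrt n$ saddle connections issued from $z$ are shorter than the loops we study. We use instead a surgery which changes only small branches of the tree dual to the Delaunay triangulation. The exact value of the Siegel--Veech constant then shows that almost no balanced loop escapes this surgery. Finally, we show that the Cheeger constant is asymptotically attained on a single loop.

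\subsection{Reader's guide}
Volumes and Siegel--Veech constants are collected in \S\ref{sec:volumes}. Delaunay polygons are described in \S\ref{sec:delaunay}, and the surgery in \S\ref{sec:surgery}. Theorem~\ref{th:loops} is proved in \S\ref{sec:trees} and Theorem~\ref{th:cheeger} in \S\ref{sec:cheeger}.

\subsection{Historical remarks}
M.~Mirzakhani~\cite{Mirzakhani} proved that the Cheeger constant of a Weil--Petersson random hyperbolic surface of large genus stays away from zero. The use of volumes to compute factorial moments goes back to Mirzakhani and Petri~\cite{MP}. It was adapted to translation surfaces by Masur, Rafi and Randecker~\cite{MRR}, who compute the moments only on configurations where a surgery is possible. We borrow this idea. The first moments of loops on $X_n$, and the Gamma law for the areas they enclose, also appear in~\cite{RZ}. Tree-like decompositions of hyperelliptic surfaces are well known, see for example~\cite{DU}. Poisson marks on $\cT$ were studied by Aldous and Pitman~\cite{AP}.

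\section{Volumes and Siegel--Veech constants}\label{sec:volumes}

\subsection{Normalization of the measure}
For $n\ge3$ let $\cQ_n=\cQ(n-4,-1^n)$, with the $n$ poles labelled and with no condition on the area $A$. The remaining point $z$ has cone angle $(n-2)\pi$. It is a marked point when $n=4$ and a distinguished pole when $n=3$.

Join $z$ to the poles by disjoint topological arcs, and let $w_1,\dots,w_n$ be twice their periods. With suitable signs $\sum w_i=0$, and any $n-1$ of the $w_i$ are local coordinates. Let $\mu$ be the Lebesgue measure in these coordinates. This is the normalization of~\cite[\S3.1, \S4.1]{AEZ}, where a chain of arcs is used instead of a star; the change of basis is unimodular. In the conventions of that paper $V_n:=\Vol\cQ_1(n-4,-1^n)$ equals $2(n-1)\,\mu\{A\le1/2\}$.

\begin{NNTheorem}[{Athreya--Eskin--Zorich~\cite[Theorem~1.1 and \S4.9]{AEZ}}]
One has
$$
V_n=2\pi^{n-3/2}\,\frac{\Gamma(\frac n2-1)}{\Gamma(\frac{n-1}2)}\,.
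$$
For $n\ge5$, the mean number of saddle connections of length at most $L$ joining $z$ to a given pole, over surfaces of area $A$ in $\cQ_n$, equals
\begin{equation}\label{eq:typeI}
(n-3)\,\frac{V_{n-1}}{V_n}\cdot\frac{\pi L^2}{A}\,.
\end{equation}
\end{NNTheorem}

By homogeneity,
\begin{equation}\label{eq:Z}
Z_n:=\int_{\cQ_n}e^{-A}\,d\mu=2^{n-2}(n-2)!\,V_n\,,
\end{equation}
and Stirling's formula gives~\eqref{eq:cayley}.

\begin{Convention}\label{conv}
From now on a random surface $X\in\cQ_n$ has the law $\P_n=Z_n^{-1}e^{-A}\mu$. We write $G_j$ for a Gamma variable of shape $j$ and mean $j$, with $G_0=0$. The area of $X$ is distributed as $G_{n-1}$, so $A/n\to1$ in probability. Dividing all lengths on $X$ by $\sqrt{2A}$ we get $X_n$. The letter $C$ denotes constants independent of $n$.
\end{Convention}

\subsection{Loops and caps}
The two discs bounded by a loop are its \emph{caps}. Each contains at least two poles. We also consider \emph{degenerate loops}: a saddle connection from $z$ to a pole, traversed there and back. A degenerate loop is twice as long as the saddle connection, and one of its caps has one pole and zero area. Put
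$$
Y_1=1,\qquad Y_2=4,\qquad Y_k=(k-2)Z_k\quad(k\ge3)\,.
$$

\begin{proposition}\label{pr:SV}
Let $I$ be a set of $k$ poles, $1\le k\le n-1$. For every measurable $f\ge0$,
\begin{equation}\label{eq:SV}
\E_n\sum_\gamma f(|\gamma|,a,a')=\frac{Y_kY_{n-k}}{Z_n}\int_0^\infty\E f(r,G_{k-1},G'_{n-k-1})\,\pi r\,dr\,.
\end{equation}
The sum is over the loops, possibly degenerate, separating $I$ from the other poles; $a$ and $a'$ are the areas of the cap containing $I$ and of the other cap; the two Gamma variables are independent.
\end{proposition}

\begin{proof}
For $k\ge2$ consider the space of caps with $k$ labelled poles and with boundary holonomy $\pm w$. Any $k-1$ of the corresponding $w_i$ are local coordinates on it. They define a measure $\nu_{k,w}$. A linear map of determinant $s>0$ multiplies areas by $s$ and these measures by $s^{k-1}$. Since such a map can send $w$ to any nonzero vector,
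$$
\nu_{k,w}\{\area\in da\}=Y'_k\,\frac{a^{k-2}}{(k-2)!}\,da
$$
for some $Y'_k$ independent of $w$. For $k=1$ there is a single cap for each $\pm w$, and we put $Y_1'=1$.

Two caps with the same boundary holonomy can be glued in exactly one way so that their corners match. The holonomy $w$ is a signed sum of the $w_i$ with $i\in I$. Hence the measure $\mu$, lifted to the space of pairs $(X,\gamma)$, is $\nu_{k,w}\otimes\nu_{n-k,w}\,d^2w$ with $w\in\C/\pm$. This proves~\eqref{eq:SV} with $Y'$ in place of $Y$.

Apply this formula in $\cQ_{k+1}$ to degenerate loops of length at most $r$ around a given pole. For $k\ge4$, by~\eqref{eq:typeI} and $\E_{k+1}A^{-1}=1/(k-1)$, we get
$$
\frac{Y'_k}{Z_{k+1}}\cdot\frac{\pi r^2}{2}=(k-2)\frac{V_k}{V_{k+1}}\cdot\frac{\pi r^2}{4(k-1)}\,.
$$
By~\eqref{eq:Z} this says $Y'_k=Y_k$. For $k=3$ the point $z$ is a marked point on a pillowcase, and the position of $z$ together with the saddle connection is freely parameterized by $\pm w$. So $Y'_3=Z_3$. A cap with two poles is a cylinder folded at the top. In terms of its height $h$ and twist $t\in[0,|w|)$ we have $Y_2'=\int e^{-h|w|}\,4\,dh\,dt=4$.
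\end{proof}

By~\eqref{eq:cayley}, $Y_k/k!$ is comparable to $(2\pi)^kk^{-3/2}$. This gives the bound which we use in all error estimates.

\begin{corollary}\label{cor:bound}
For $1\le k\le n/2$ and $f\ge0$,
$$
\E_n\sum f(|\gamma|,a)\le Cnk^{-3/2}\int_0^\infty\E f(r,G_{k-1})\,r\,dr\,,
$$
where the sum is over all caps with $k$ poles, $\gamma$ is the boundary of the cap, and $a$ is its area.
\end{corollary}

\section{Delaunay polygons}\label{sec:delaunay}

\subsection{Coordinates}
By an \emph{$n$-gon} we mean a disc glued from $n-2$ positively oriented Euclidean triangles in $\C$ along $n-3$ \emph{diagonals}, with $n$ labelled \emph{sides}, considered up to translation. It need not be embedded in $\C$. Its \emph{edges} are the sides and the diagonals. We give the space of $n$-gons the Lebesgue measure in any $n-1$ side vectors. Equivalently, this is the Lebesgue measure on the positions of the vertices modulo translation.

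For a diagonal $e$ with opposite angles $\alpha,\beta$ put $\theta(e)=\pi-\alpha-\beta$. For a side $e$ with opposite angle $\alpha$ put $\theta(e)=\pi/2-\alpha$. The polygon is \emph{Delaunay} if $\theta(e)>0$ for all edges. Let $\cD_n$ be the space of Delaunay $n$-gons.

Folding each side of a polygon $P$ at its midpoint produces a surface in $\cQ_n$. The vertices become $z$, the midpoints become the poles, and the side vectors are the coordinates $w_i$. The diagonals become loops, and the sides become degenerate loops.

\begin{lemma}\label{lm:model}
Up to sets of measure zero, folding is a two-to-one map from $\cD_n$ onto $\cQ_n$ which locally preserves the measure. In particular $\int_{\cD_n}e^{-A}=2Z_n$.
\end{lemma}

\begin{proof}
For almost every $X$, the double cover $\hat X$ has a unique Delaunay triangulation with vertices at the preimages of $z$. It is characterized by the property that the two angles opposite to each edge have sum less than $\pi$; see~\cite[\S4]{MS} and~\cite{BS}. By uniqueness it is invariant under the covering involution. The involution has derivative $-1$, so it preserves no triangle. Hence the preimages of the $n$ poles are exactly the midpoints of the invariant edges.

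Since the angle at $z$ is $(n-2)\pi$, the quotient consists of $n-2$ triangles. Of their $3n-6$ sides, $n$ are folded and the others form $n-3$ pairs. So the dual graph is a tree. Cutting along the folds we get a Delaunay $n$-gon, defined up to $P\mapsto-P$. Conversely, the triangles of a Delaunay $n$-gon lift to the Delaunay triangulation of $\hat X$.
\end{proof}

We use the notation $\P_n$ also for the corresponding law on $\cD_n$. Every $P\in\cD_n$ satisfies
\begin{equation}\label{eq:theta}
\sum_e2\theta(e)=(n-2)\pi\,,\qquad\sum_e\theta(e)\,|e|^2\le4A\,.
\end{equation}
Indeed, the first sum equals $2\pi(n-3)+\pi n-2\pi(n-2)$. For the second, recall that four times the area of a triangle is $\sum|e|^2\cot\alpha_e$, where $\alpha_e$ is opposite to $e$. For a diagonal, $\cot\alpha+\cot\beta\ge2\tan(\theta/2)\ge\theta$. For a side, $\cot\alpha=\tan\theta\ge\theta$.

\subsection{Typical edges}
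A \emph{branch} at a diagonal $e$ is one of the two parts into which $e$ cuts the polygon. Its \emph{size} is the number of sides of the polygon which it contains. If $e$ is a side, the branch at $e$ is $e$ itself, of size $1$ and area $0$.

Put $M=n^{1/10}$. An edge $e$ of a polygon with more than $2M$ sides is \emph{typical} if $|e|\le M/2$, there is a branch at $e$ of size at most $M$ and area at most $M/2$, and all edges of the triangle adjacent to $e$ outside this branch have length at least $1/M$.

\begin{lemma}\label{lm:typical}
Fix $\eta>0$. Uniformly in $\eta n\le k\le n$, we have
$$
\E_k\sum_{e\text{ not typical}}\theta(e)=o(k)\qquad\text{as }n\to\infty\,.
$$
\end{lemma}

\begin{proof}
Let $R=M^{1/8}$. By~\eqref{eq:theta} the edges longer than $R$ contribute $O(k/R^2)$. For the other edges we use $\theta\le\pi$ and Corollary~\ref{cor:bound}. By Markov's inequality $\P(G_{l-1}>M/2)\le2l/M$. So the expected number of edges of length at most $R$ whose branch of smaller size has size greater than $M$ or area greater than $M/2$ is at most
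$$
CkR^2\sum_{l\ge1}l^{-3/2}\min(1,2l/M)=O(kM^{-1/4})\,.
$$
Finally, the expected number of edges shorter than $1/M$ is $O(k/M^2)$, and each of them shares a triangle with at most five edges.
\end{proof}

\section{Surgery on necks}\label{sec:surgery}

In this section and the next we fix $\kappa,T>0$ and a continuous function $p(x,t)$ with values in $[0,1]$, supported in $[\kappa,1-\kappa]\times[0,T]$, such that $p(x,t)=p(1-x,t)$. We put
$$
\psi(x)=\int_0^\infty p(x,t)\,t\,dt\,,\qquad p(\gamma)=p\big(k/n,\,n^{1/4}|\gamma|\big)\,,
$$
where $k$ is the number of poles in one of the caps of the loop $\gamma$. We always assume that $n$ is large.

\subsection{Necks and their configurations}

\begin{definition}\label{def:neck}
A diagonal $w$ of $P\in\cD_n$ is a \emph{neck} if $|w|\le Tn^{-1/4}$, both branches at $w$ have size at least $\kappa n$, and each of the two triangles $\Delta$ adjacent to $w$ can be written as $\Delta=abc$, with $w=ab$, so that:
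\begin{enumerate}
\item the branch $B$ at $bc$ which does not contain $\Delta$ has size at most $M$ and area at most $M$;
\item the diagonal $e=ac$ has length at most $M$, and all edges of the triangle $\Delta^+$ on the other side of $e$ have length at least $1/M$;
\item the angle $\varphi$ of $\Delta$ at $a$ exceeds the angle $\alpha$ of $\Delta^+$ opposite to $e$.
\end{enumerate}
\end{definition}

Since $\kappa n>2M$, the names $a,b,c$ are determined by~(1). We call the triple $(\Delta,B,\Delta^+)$ an \emph{end} of the neck.

Distinct ends, of the same neck or of different necks, do not interfere. Indeed, $\Delta$ has exactly one edge shorter than $1/(2M)$, and $\Delta^+$ has none. Hence the triangles $\Delta$ are distinct from each other and from all triangles $\Delta^+$. No $\Delta$ lies in a branch $B$, because both branches at a neck are large. It follows that no $\Delta^+$ lies in a branch $B$, and that the branches $B$ have no triangle or side in common.

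An ordered $j$-tuple of distinct necks $w^1,\dots,w^j$ cuts $P$ into $j+1$ pieces. It defines a \emph{configuration} $\tau$: a partition of $\{1,\dots,n\}$ into $j+1$ nonempty blocks, together with a tree whose vertices are the blocks and whose edges are numbered $1,\dots,j$. We write $k_v$ for the cardinality of the block $v$ and $d_v$ for its degree in the tree. We write $x_i$ for the fraction of the labels on one side of the edge $i$.

Let $F(\tau)$ be the expectation of the sum of $\prod_ip(w^i)$ over all tuples of necks with configuration $\tau$. Define
\begin{equation}\label{eq:Fstar}
F^*(\tau)=\frac1{Z_n}\prod_vZ_{k_v}(k_v-2)^{d_v}\prod_{i=1}^j\frac{\pi\,\psi(x_i)}{\sqrt n}
\end{equation}
if all $k_v\ge3$, and $F^*(\tau)=0$ otherwise.

\begin{proposition}\label{pr:surgery}
Fix $j\ge1$ and $\eta>0$. Then $F(\tau)\le CF^*(\tau)$ for all configurations with $j$ edges. Moreover, $F(\tau)=(1+o(1))F^*(\tau)$, uniformly over the configurations in which all $k_v\ge\eta n$.
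\end{proposition}

The rest of the section proves this proposition.

\subsection{Collapsing}
Cut $P$ along $w^1,\dots,w^j$. At each of the $2j$ ends, delete $\Delta$, apply to $B$ the orientation-preserving similarity which fixes $c$ and sends $b$ to $a$, and glue the image of $B$ to $\Delta^+$ along $e$. If $B$ is a side, then $e$ becomes a side and inherits its label. The piece $v$ becomes a $k_v$-gon $P_v$. It contains a triangle $\Delta^+$, so $k_v\ge3$.

The polygons $P_v$ are Delaunay. Only the edges $e$ need to be checked. If $bc$ is a diagonal, let $\beta$ be the angle of $B$ opposite to it. Condition~(3) and the Delaunay condition at $bc$ read $\alpha<\varphi<\pi-\beta$. If $bc$ is a side, they read $\alpha<\varphi<\pi/2$. In both cases they are equivalent to
\begin{equation}\label{eq:window}
\alpha<\varphi<\alpha+\theta(e)\,,
\end{equation}
where $\theta(e)$ is computed in $P_v$. In particular $\theta(e)>0$.

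The polygon $P$ and the tuple of necks can be recovered from $\tau$ and the following data:
\begin{itemize}
\item the polygons $P_v\in\cD_{k_v}$;
\item the vectors $w^i\in\C$, where each neck is oriented as part of the boundary of the branch containing side number $1$;
\item for each end, an edge $e$ of the corresponding $P_v$, a branch at $e$, and an endpoint $a$ of $e$.
\end{itemize}

We now compare the measures. The vectors $w^i$, together with all but one of the sides of $P$ in each piece, are unimodular linear coordinates for $P$. So we may fix the $w^i$ and treat the pieces separately. Consider an end whose branch $B$ has size $l$. Within its piece, the vertex $b$ and the $l-1$ vertices of $B$ other than $b,c$ belong only to $\Delta\cup B$. We have $b=a\pm w^i$. The other $l-1$ vertices are obtained from the corresponding vertices of $P_v$ by
$$
u\mapsto c+\rho\,(u-c),\qquad\rho=\frac{b-c}{a-c}=1+O(Mn^{-1/4})\,.
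$$
The vertices $a$ and $c$ belong to $\Delta^+$, so they are not moved at any end. The change of variables is therefore triangular, and each end contributes the factor $|\rho|^{2(l-1)}=1+O(M^2n^{-1/4})$ to the Jacobian. Each end changes the area by at most
$$
\area(\Delta)+\big|1-|\rho|^{-2}\big|\area(B)=O(M^2n^{-1/4})\,.
$$
Since $M^2n^{-1/4}\to0$, we obtain, uniformly,
\begin{equation}\label{eq:measure}
e^{-\area(P)}\,dP=(1+o(1))\prod_ve^{-\area(P_v)}\,dP_v\,\prod_id^2w^i\,.
\end{equation}

\subsection{The upper bound}
We integrate~\eqref{eq:measure} over all data satisfying~\eqref{eq:window}. The measure on the right is invariant under separate rotations of the $P_v$ and of the $w^i$, so we may average over these rotations. The incidence graph of pieces and necks is a tree. Hence the $2j$ relative rotations at the ends are independent and uniform on the circle.

For given $e$ and $a$, condition~\eqref{eq:window} holds with probability $\theta(e)/2\pi$. By~\eqref{eq:theta}, the sum of these probabilities over $e$ and $a$ equals $(k_v-2)/2$. Ignoring for a moment the choice of branches, the total is
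$$
\frac1{2Z_n}\prod_v2Z_{k_v}\Big(\frac{k_v-2}2\Big)^{d_v}\prod_i\int_0^\infty p(x_i,n^{1/4}r)\,2\pi r\,dr=F^*(\tau)\,.
$$
The powers of $2$ cancel because there are $j+1$ blocks and $\sum d_v=2j$. Each branch can be chosen in at most two ways, and in at most one way if $k_v>2M$. This proves both upper bounds in Proposition~\ref{pr:surgery}.

\subsection{The lower bound}
Suppose that all $k_v\ge\eta n$. We keep only the data satisfying~\eqref{eq:window} and $\prod p(w^i)>0$ in which all chosen edges are typical, the chosen branches are those of size at most $M$, and no chosen edge coincides with another or lies in the branch of another.

A branch of size at most $M$ has at most $2M$ edges, so their total weight $\sum\theta(e)$ is $O(M)=o(k_v)$. By Lemma~\ref{lm:typical}, the typical edges carry a fraction of the weight which tends to $1$ in probability. So the data we keep contribute $(1-o(1))F^*(\tau)$ to the integral.

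It remains to check that such data come from necks. Reverse the surgery: at each end insert the triangle $abc$ and apply the inverse similarity to the branch; then glue the pieces along the $w^i$. The resulting polygon is Delaunay at $bc$ by~\eqref{eq:window}. It is Delaunay at $ac$, since the angle at $b$ is less than $\pi-\varphi<\pi-\alpha$. It is Delaunay at $w^i$, since $w^i$ is the shortest edge of both adjacent triangles. The other Delaunay conditions are unchanged. Conditions (1)--(3) of Definition~\ref{def:neck} follow from the definition of a typical edge and from~\eqref{eq:window}. Collapsing these necks returns the original data. Proposition~\ref{pr:surgery} is proved. \qed

\section{Comparison with random trees}\label{sec:trees}

\subsection{Labelled trees}
Let $\cT_n$ be a uniform tree on the vertex set $\{1,\dots,n\}$. We use the theorem of Aldous~\cite{Aldous} in the following form: for every $r$, the matrix of distances between $r$ independent uniform vertices of $\cT_n$, divided by $\sqrt n$, converges in distribution to the matrix of distances between $r$ points of $\cT$ sampled independently from the mass measure. We also use the classical formula for the distance $d$ between two such vertices,
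\begin{equation}\label{eq:tail}
\P(d\ge l)=\prod_{i=1}^l\Big(1-\frac in\Big)\le e^{-l^2/2n}\,.
\end{equation}
For an edge $e$ of $\cT_n$ let $x_e$ be the fraction of the vertices on one side of $e$. Put
$$
\Lambda_n=\frac1{\sqrt n}\sum_e\psi(x_e)\,,\qquad\Lambda=\int_\cT\psi(m(u))\,\lambda(du)\,.
$$

\begin{lemma}\label{lm:crt}
For every $j$ we have $\E\Lambda_n^j\to\E\Lambda^j$. Moreover $\E e^\Lambda<\infty$.
\end{lemma}

\begin{proof}
First replace $\psi$ by $x^r(1-x)^s+x^s(1-x)^r$ with $r,s\ge1$. Then $\sqrt n\,\Lambda_n$ is the conditional expectation, given $\cT_n$, of the distance between the subtrees spanned by $r$ and by $s$ independent uniform vertices. The same description holds for $\Lambda$ on $\cT$. This distance is a continuous function of the distance matrix, bounded by one of its entries. Mixed moments of such conditional expectations are expectations of continuous functions of larger samples. They converge by Aldous's theorem and~\eqref{eq:tail}.

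The function $\psi(x)/(x(1-x))$ is continuous and symmetric on $[0,1]$. So for every $\varepsilon>0$ there is a linear combination of the above polynomials which differs from $\psi$ by at most $\varepsilon x(1-x)$. The resulting error in $\Lambda_n$ is at most $\varepsilon n^{-1/2}\E(d\,|\,\cT_n)$. By~\eqref{eq:tail} this is $O(\varepsilon)$ in each $L^j$, uniformly in $n$, and similarly for $\Lambda$. This proves the first claim. The second follows from $\psi\le Cx(1-x)$, Jensen's inequality and~\eqref{eq:tail}.
\end{proof}

\subsection{Factorial moments}

\begin{lemma}\label{lm:moments}
For every $j\ge1$, both $\sum_\tau F(\tau)$ and $\sum_\tau F^*(\tau)$ tend to $\E\Lambda^j$. The sums are over all configurations with $j$ edges.
\end{lemma}

\begin{proof}
An ordered $j$-tuple of distinct edges of $\cT_n$ also defines a configuration. To recover the tree and the tuple from $\tau$, one chooses a tree on each block and the endpoints of the $j$ edges. By Cayley's formula, the tuples with configuration $\tau$ contribute
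$$
H(\tau)=\frac1{n^{n-2}}\prod_vk_v^{\,k_v-2}\,k_v^{\,d_v}\prod_{i=1}^j\frac{\psi(x_i)}{\sqrt n}
$$
to $\E\Lambda_n^j$. Tuples with a repeated edge contribute $O(n^{-1/2}\,\E\Lambda_n^{j-1})$. Hence $\sum_\tau H(\tau)\to\E\Lambda^j$.

Substitute~\eqref{eq:cayley} in~\eqref{eq:Fstar}. The exponential factors cancel since $\sum k_v=n$, and the powers of $\pi$ cancel since there are $j+1$ blocks. Thus $F^*\le CH$ for all configurations, and $F^*=(1+o(1))H$ uniformly when all $k_v\ge\eta n$.

By Proposition~\ref{pr:surgery}, it remains to bound the sum of $H(\tau)$ over configurations with some $k_v<\eta n$. Fix the abstract tree and the numbers $k_v$. Summing over partitions and using Stirling's formula we get at most
$$
Cn^{-j}\prod_v(k_v/n)^{d_v-5/2}\,.
$$
The term vanishes unless $k_v\ge\kappa n$ at every leaf of the tree. At the other vertices the exponent is at least $-1/2$. Eliminating the variable of one leaf, we bound the sum by a product of $j$ Riemann sums for $\int_0^1x^{-1/2}dx$. The part where some $k_v<\eta n$, with $\eta<\kappa$, is $O(\sqrt\eta)$. Let $\eta\to0$.
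\end{proof}

\begin{proposition}\label{pr:cox}
Under $\P_n$, the point process $\{(x(\gamma),n^{1/4}|\gamma|)\}$ of loops converges in distribution to $\{(m(u_i),t_i)\}$, where, conditionally on $\cT$, the points $(u_i,t_i)$ form a Poisson process of intensity $\lambda(du)\,t\,dt$. The same is true if $x(\gamma)$ is replaced by the smaller of the fractions of the poles in the two caps.
\end{proposition}

\begin{proof}
For $j=1$, Proposition~\ref{pr:SV} says that $\sum_\tau F^*(\tau)$ is exactly the expectation of $\sum p(\gamma)$ over \emph{all} loops, whereas $\sum_\tau F(\tau)$ counts only the necks. By Lemma~\ref{lm:moments} the difference tends to zero. Therefore
$$
\E_n\prod_{\text{loops}}(1-p(\gamma))-\E_n\prod_{\text{necks}}(1-p(\gamma))\to0\,.
$$
Expand the second product by inclusion--exclusion. Its partial sums are alternately upper and lower bounds, and the expectation of the $j$th term tends to $(-1)^j\,\E\Lambda^j/j!$. Since $\E e^\Lambda<\infty$, we get
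$$
\E_n\prod_{\text{loops}}(1-p(\gamma))\to\E e^{-\Lambda}=\E\exp\Big(-\int_\cT\int_0^\infty p(m(u),t)\,t\,dt\,\lambda(du)\Big).
$$
This is convergence of Laplace functionals, and proves the statement for fractions of poles.

The expected number of loops of length at most $Tn^{-1/4}$ with at least $\kappa n$ poles in each cap is bounded. By~\eqref{eq:SV} and Chebyshev's inequality, with probability tending to $1$ each of their caps has area within $n^{2/3}$ of its number of poles. By Corollary~\ref{cor:bound} and the exponential tail of the Gamma law, with probability tending to $1$ no loop of length at most $Tn^{-1/4}$ has a cap with fewer than $\kappa n$ poles and area greater than $2\kappa n$. Since $A/n\to1$ and $\kappa,T$ are arbitrary, the two point processes have the same limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:loops}]
By Convention~\ref{conv}, passing from $X$ to $X_n$ divides lengths by $(1+o(1))\sqrt{2n}$. So the coordinate $t$ of Proposition~\ref{pr:cox} is divided by $\sqrt2$, and $t\,dt$ becomes $2t\,dt$.
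\end{proof}

\section{From loops to the Cheeger constant}\label{sec:cheeger}

\subsection{The best loop}
Put
$$
\h_*(X)=\inf_\gamma\frac{|\gamma|}{x(\gamma)A}\,,
$$
where $\gamma$ runs over the nondegenerate loops. Lifting a domain to $\hat X$ doubles its area and its perimeter, so
\begin{equation}\label{eq:easy}
\h(\hat X)\le\h(X)\le\h_*(X)\,.
\end{equation}

\begin{lemma}\label{lm:best}
For every $s>0$, $\ \P_n(n^{5/4}\h_*>s)\to\E e^{-s^2W/2}$.
\end{lemma}

\begin{proof}
If $|\gamma|\le sn^{-5/4}x(\gamma)A$, then $|\gamma|\le sn^{-5/4}a$ for the area $a$ of either cap. We have $\E G_{k-1}^2\le k^2$. So by Corollary~\ref{cor:bound} the expected number of such loops having a cap with fewer than $\kappa n$ poles is at most
$$
C\sum_{k<\kappa n}nk^{-3/2}\cdot s^2n^{-5/2}k^2\le Cs^2\kappa^{3/2}\,.
$$
The remaining loops are described by Proposition~\ref{pr:cox}, and for them the fractions of area and of poles agree asymptotically. The limit process has no point in $\{x\ge\kappa,\ t\le sx\}$ with probability
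$$
\E\exp\Big(-\frac{s^2}2\int_{\{m\ge\kappa\}}m^2\,d\lambda\Big),
$$
and for all but countably many $\kappa$ it almost surely has no point on the boundary of this set. Let $\kappa\to0$.
\end{proof}

\subsection{Straightening curves}
Let $n\ge5$, and let $\tilde X$ be the universal cover of $\hat X$. Its only cone points are the lifts of $z$, and their angles exceed $2\pi$. So $\tilde X$ is a CAT(0) space; we refer to~\cite[Chapters II.2 and II.6]{BH} for the standard facts used below.

Let $Y$ be either $X$ or $\hat X$. Then $Y$ is the quotient of $\tilde X$ by a discrete cocompact group of isometries with derivative $\pm1$, in which point stabilizers have order at most $2$. A \emph{segment} in $Y$ is the image of a saddle connection of $\tilde X$. The segments in $X$ are the loops, including the degenerate ones.

\begin{lemma}\label{lm:straight}
Every piecewise smooth closed curve of length $\ell$ in $Y$ is homotopic, inside a set of area at most $Cn\ell^2$, to a closed curve of length at most $\ell$ which is constant, or is a concatenation of segments, or is the image of a geodesic of $\tilde X$ avoiding the cone points.
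\end{lemma}

\begin{proof}
The $r$-neighborhood of $z$, or of its preimage in $\hat X$, has area at most $Cnr^2$. A ball of radius $r$ in $\tilde X$ is a Euclidean disc or lies within distance $2r$ of a cone point. So its image in $Y$ has area at most $Cnr^2$.

Lift the curve to a path from $y_0$ to $gy_0$, where $g$ is a deck transformation. If $g$ has a fixed point, then $g^2=1$, and $g$ fixes the midpoint of the geodesic $[y_0,gy_0]$. Contracting the path to this midpoint along geodesics gives a null-homotopy inside the image of a ball of radius $2\ell$.

Otherwise $g$ has an axis. Let $y_1$ be the point closest to $y_0$ in the union of the axes of $g$. First deform the path to $[y_0,gy_0]$ inside the ball of radius $\ell$ about $y_0$. Then consider the geodesics $[y,gy]$, as $y$ moves along $[y_0,y_1]$. By convexity their lengths are at most $\ell$.

We claim that for $y\ne y_1$ the geodesic $[y,gy]$ contains a cone point. If not, it is straight, with some direction $v$, and its image under $g$ leaves the regular point $gy$ in direction $\pm v$. If the sign is $+$, then $y$ lies on an axis. If it is $-$, then $g$ exchanges $y$ and $gy$ and has a fixed point. Both are excluded. So this part of the homotopy stays within distance $\ell$ of the cone points. It ends with the image of an axis, which has one of the last two forms in the statement.
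\end{proof}

For almost every $X$, each maximal cylinder is a cap with two poles, which we call a \emph{pocket}; see~\cite[\S2.1]{AEZ}. A curve of the last type in Lemma~\ref{lm:straight} lies in a pocket of circumference at most $\ell$, or in the cylinder of $\hat X$ over such a pocket.

We apply the lemma as follows. The boundary of a domain $U\subset Y$ is, modulo $2$, a sum of closed curves of total length at most $L=|\partial U|$. Straighten each of them. The homotopies form a $2$-chain, whose degree modulo $2$ vanishes outside their images. So the sum of the new curves bounds modulo $2$ a set $U'$ with
\begin{equation}\label{eq:diff}
\area(U\mathbin\triangle U')\le CnL^2\,.
\end{equation}

\subsection{The sphere}
Put $L_n=n^{-1/4}\log n$. By Lemma~\ref{lm:best}, Corollary~\ref{cor:bound} and Markov's inequality, the following hold with probability tending to $1$:
\begin{enumerate}
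\item[(a)] $n/2\le A\le2n$ and $\h_*\le L_n/(2n)$;
\item[(b)] there are at most $\sqrt n\log^3n$ loops, degenerate or not, of length at most $2L_n$;
\item[(c)] the pockets of circumference at most $2L_n$ have total area at most $\sqrt n\log^3n$.
\end{enumerate}
We assume (a)--(c) in the next two propositions. By~\eqref{eq:easy} and~(a), only domains of perimeter $L\le L_n$ can give a ratio below $\h_*$, on $X$ or on $\hat X$. By approximation we may take them polygonal.

\begin{proposition}\label{pr:sphere}
$\h(X)\ge(1-CL_n^2)\,\h_*(X)$.
\end{proposition}

\begin{proof}
A cycle modulo $2$ on the sphere bounds two complementary sets. Call the smaller of their areas its \emph{filling}. The filling is subadditive. The filling of a loop $\gamma$ is at most $|\gamma|/\h_*$, and that of a degenerate loop is zero. A closed curve in a pocket of circumference at most $\ell\le L_n$ has filling at most the area of the pocket. By~(c) the pocket is the smaller cap of its boundary, so this area is at most $\ell/\h_*$. Hence~\eqref{eq:diff} gives
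$$
\min\{\area(U),\area(X\setminus U)\}\le\frac L{\h_*}+CnL^2\le\frac L{\h_*}\,(1+CL_n^2)\,,
$$
where the last step uses~(a).
\end{proof}

\subsection{The double cover}
Let $\iota$ be the covering involution of $\hat X$.

\begin{proposition}\label{pr:cover}
$\h(\hat X)\ge(1-o(1))\,\h(X)$.
\end{proposition}

\begin{proof}
Let $U\subset\hat X$ have perimeter $L\le L_n$ and area at most $A$, which is half of the area of $\hat X$. Put $D=U\setminus\iota U$. We first show that $\area(D)=o(n)$, uniformly in $U$.

Let $K\subset X$ be the union of $z$ and of all loops counted in~(b), and let $\hat K$ be its preimage in $\hat X$. The perimeter of $D$ is at most $2L_n$. Straighten $\partial D$, and push each regular closed geodesic to the boundary of its cylinder. By~\eqref{eq:diff} and~(c) we obtain a union $D'$ of components of $\hat X\setminus\hat K$ with $\area(D\mathbin\triangle D')=o(n)$.

A component containing the preimage of a pole is $\iota$-invariant. The components of $D'$ of this kind lie in $D'\cap\iota D'$. This set has area $o(n)$, because $D\cap\iota D=\varnothing$. Every other component lies over a component of $X\setminus K$ containing no pole. Since $K$ is connected, the latter is an open flat disc without cone points. By the isoperimetric inequality for flat discs~\cite{Weil}, its area is at most the square of its perimeter divided by $4\pi$. By~(b) these perimeters have sum at most $4n^{1/4}\log^4n$. So the total area of these discs is $o(n)$, and $\area(D)=o(n)$.

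Now let $U_1\supset U_2$ be the images in $X$ of $U\cup\iota U$ and of $U\cap\iota U$. Let $a_1,a_2$ be their areas. Then
$$
a_1+a_2=\area(U)\le A,\qquad a_1-a_2=\area(D),\qquad|\partial U_1|+|\partial U_2|\le L\,.
$$
If $a_1\le A/2$, we get $L\ge\h(X)\area(U)$. Otherwise $\area(U)\ge A/2\ge n/4$ and $a_2\le A-a_1\le A/2$, so
$$
L\ge\h(X)\,(a_2+A-a_1)\ge2a_2\,\h(X)=\h(X)\big(\area(U)-\area(D)\big).
$$
The right-hand side equals $(1-o(1))\,\h(X)\area(U)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cheeger}]
By~\eqref{eq:easy} and Propositions~\ref{pr:sphere} and~\ref{pr:cover}, the ratios of $\h(\hat X)$, $\h(X)$ and $\h_*(X)$ tend to $1$ in probability. By Convention~\ref{conv},
$$
n^{3/4}\,\h(X_n)=n^{3/4}\sqrt{2A}\;\h(X)=(\sqrt2+o(1))\,n^{5/4}\,\h_*(X)
$$
in probability. Applying Lemma~\ref{lm:best} with $s/\sqrt2$ in place of $s$ we obtain~\eqref{eq:law}.
\end{proof}

\end{document}
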